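\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[british]{babel}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GK}{\mathrm{GKdim}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\DD}{D^{\vee}_{\xi}}
\newcommand{\oB}{\overline{B}}
\newcommand{\oN}{\overline{N}}
\newcommand{\bs}{[\![}
\newcommand{\js}{]\!]}
\newcommand{\bg}{(\!(}
\newcommand{\jg}{)\!)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\begin{document}
\title{Finiteness of generalized Montr\'eal functors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
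Let $G$ be a split reductive group with connected centre over a finite extension $L$ of $\Qp$. We prove that Breuil's generalization of Colmez's functor attaches a finite dimensional $(\varphi,\Gamma)$-module to every admissible mod $p$ representation of $G$ whose Gelfand--Kirillov dimension is at most the $\Qp$-dimension of the flag variety. If the Gelfand--Kirillov dimension is smaller, the functor vanishes. Both statements follow from a sharp inequality, a mod $p$ counterpart of Rodier's theorem on Whittaker models, which bounds the dimension of the $(\varphi,\Gamma)$-module by the growth of the invariants under congruence subgroups. We deduce finiteness for families and for Banach representations. In particular, for $p>2$ and any $L$, the functor is finite dimensional on all admissible unitary Banach representations of $\GL_2(L)$ with an infinitesimal character.
\end{abstract}

\tableofcontents

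\section{Introduction}

The $p$-adic Langlands correspondence for $\GL_2(\Qp)$ is realized by Colmez's Montr\'eal functor \cite{Co}, which passes from representations of the group to \'etale $(\varphi,\Gamma)$-modules. Its usefulness rests on a finiteness theorem: admissible representations of finite length give finite dimensional Galois representations. Much work has gone into extending the functor to other groups. Schneider and Vign\'eras \cite{SV} defined a functor with values in modules over the Iwasawa algebra of a compact unipotent group. Robba rings for uniform pro-$p$ groups were constructed and studied by Schneider and Z\'abr\'adi \cite{Z1}, and by \cite{Z2} the \'etale $(\varphi,\Gamma)$-modules of finite rank over a variant of these rings again correspond to Galois representations. Breuil \cite{Br} then defined a functor $\DD$ for every split reductive group $G$ with connected centre over a finite extension $L$ of $\Qp$. For $L=\Qp$ it can be recovered from the functor of Schneider and Vign\'eras \cite{EZ}. It is in terms of $\DD$ that Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} state their conjectures on the mod $p$ cohomology of unitary groups.

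What this theory lacks is the finiteness theorem. By definition $\DD(\pi)$ is only a projective limit of \'etale $(\varphi,\Gamma)$-modules. Beyond $\GL_2(\Qp)$, the cases of finite dimensionality known to us come from two sources. The first is parabolic induction, which covers the subquotients of principal series \cite{Br}. The second is \cite{BHHMS}, where $G=\GL_2(L)$, the field $L$ is unramified, and the graded Iwasawa module of $\pi^\vee$ is assumed to be killed by a power of an explicit ideal. That proof uses a microlocalization of the kind developed in the Appendix of \cite{Z1}. For the different, multivariable functor of \cite{Z3}, Jakov\'ac and Z\'abr\'adi \cite{JZ} have proved finiteness on finite length representations of $\GL_n(\Qp)$.

In this paper we prove a finiteness theorem for all $G$, all $L$ and all $p$. Let $K_n\subset G$ be the principal congruence subgroup of level $p^n$, let $f_n$ be the number of its orbits on the flag variety, and let $d$ be the dimension of the flag variety as a $\Qp$-manifold. For a smooth representation $\pi$ of $G$ over a finite field $k$ of characteristic $p$ put
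\begin{equation}\label{mu}
\mu(\pi):=\liminf_{n\to\infty}\frac{\dim_k\pi^{K_n}}{f_n}\in[0,\infty].
\end{equation}
Our main result (Theorem \ref{main}) is the inequality
\begin{equation*}
\dim_{k\bg X\jg}\DD(\pi)\leq\mu(\pi).
\end{equation*}
It is an equality for principal series. It has the following consequences.
\begin{enumerate}[$(i)$]
\item If $\pi$ is admissible of Gelfand--Kirillov dimension at most $d$, then $\DD(\pi)$ is finite dimensional. For every $G$ this becomes false if $d$ is replaced by $d+1$.
\item If $\pi$ is admissible of Gelfand--Kirillov dimension less than $d$, then $\DD(\pi)=0$.
\item The same holds for admissible unitary Banach representations. For a family over a complete noetherian local ring, $\DD$ is finitely generated as soon as the fibre at the maximal ideal is as in $(i)$.
\item If $p>2$, then $\DD$ attaches a finite dimensional Galois representation to every admissible unitary Banach representation of $\GL_2(L)$ with an infinitesimal character.
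\end{enumerate}
The hypothesis in $(i)$ is the natural one for arithmetic, since $d$ is the Gelfand--Kirillov dimension expected of the Hecke eigenspaces in the mod $p$ cohomology of definite unitary groups (cf.\ \cite{GN}). We do not prove this expectation here. Statement $(iv)$ is unconditional thanks to a recent bound of Sorgdrager \cite{So}. We also leave open whether $\DD$ is exact, and when it is nonzero.

Over the complex numbers $\mu(\pi)$ is the leading coefficient of the local character expansion, and Rodier \cite{Ro} (see also \cite{MW}) showed that this coefficient counts Whittaker models. We borrow from him the idea of conjugating $K_n$ by powers of a contracting element of the torus. In characteristic $p$ one cannot average over $K_n$, and $K_n$ has no nontrivial characters. We use traces instead, and in section \ref{fixed} we count the resulting $K_n$-fixed vectors by means of a ``volume'' modelled on Hilbert--Kunz multiplicity \cite{Mon}. We also use that $G$ acts on small open subsets of the flag variety approximately as the Borel subgroup does, a principle that comes from \cite{Co} and \cite{SVZ}. The remaining difficulty is that Breuil's functor sees only one of the directions of the unipotent radical, so that a direct count loses a factor depending on the $(\varphi,\Gamma)$-module. This factor is removed in section \ref{rank}. Families and Banach representations are treated in section \ref{further}.

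\section{Preliminaries and basic notations}

Let $L$ be a finite extension of $\Qp$ with ring of integers $o_L$ and valuation normalized by $\val(p)=1$. Let $k$ be a finite field of characteristic $p$. Dimensions without subscript are taken over $k$.

Let $\mathbf{G}$ be a split connected reductive group over $o_L$ with connected centre which is not a torus. Fix a split maximal torus and a pair of opposite Borel subgroups containing it. We write $G$, $T$, $B=TN$ and $\oB=T\oN$ for the groups of $L$-points. Let $\Phi^+$ be the set of positive roots and $\Delta$ the set of simple roots, and fix parametrizations $u_\alpha$ of the root subgroups over $o_L$. As the centre is connected, there is a cocharacter $\xi$ with $\alpha\circ\xi=\mathrm{id}$ for all $\alpha\in\Delta$. Put $s:=\xi(p)$. Then $su_\alpha(x)s^{-1}=u_\alpha(p^{\mathrm{ht}(\alpha)}x)$ for every root $\alpha$. Let $T^+$ be the set of $t\in T$ with $\val(\alpha(t))\geq0$ for all $\alpha\in\Phi^+$.

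Put $K=K_0:=\mathbf{G}(o_L)$, and for $n\geq1$ let $K_n$ be the kernel of $K\to\mathbf{G}(o_L/p^n)$. Let $N'\subset N$ be the normal subgroup generated by the root subgroups for $\Phi^+\setminus\Delta$. We denote by $N_n$, $N'_n$ and $\oB_n$ the intersections of $N$, $N'$ and $\oB$ with $K_n$. The groups $N_n$ and $N'_n$ are normal in $N_0$, and each is the product, in any order, of the groups $u_\alpha(p^no_L)$ it contains. We have
\begin{equation}\label{iwahori}
K_n=N_n\oB_n\qquad\hbox{and}\qquad t^{-1}\oB_nt\subseteq\oB_n\qquad(n\geq1,\ t\in T^+).
\end{equation}
Put $d:=[L:\Qp]\,|\Phi^+|$ and $e:=[L:\Qp]\,|\Delta|$. For $n\geq j$ we have
\begin{equation*}
[N_j:N_n]=p^{d(n-j)},\qquad[N'_j:N'_n]=p^{(d-e)(n-j)}.
\end{equation*}
The group $A:=N_0/N'_0\cong o_L^{\Delta}\cong\Zp^e$ will be written additively. Conjugation by $s$ induces multiplication by $p$ on $A$, and the image of $N_n$ in $A$ is $p^nA$.

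The group $K$ acts transitively on $G/\oB$. By \eqref{iwahori} the $K_n$-orbits for $n\geq1$ are the sets $hN_n\oB/\oB$ with $h\in K$. Their number $f_n$ satisfies $f_n=f_jp^{d(n-j)}$ for $n\geq j\geq1$. We define $\mu(\pi)$ by \eqref{mu}. If $\pi\neq0$ is an admissible smooth representation over $k$, its \emph{Gelfand--Kirillov dimension} $\GK(\pi)$ is the integer for which $\dim\pi^{K_n}/p^{n\GK(\pi)}$ stays between two positive constants (Proposition 2.18 in \cite{EP}). Thus $\mu(\pi)<\infty$ if and only if $\GK(\pi)\leq d$, and $\mu(\pi)=0$ if and only if $\GK(\pi)<d$.

If $H'\subseteq H$ is a subgroup of finite index and $v$ is a vector fixed by $H'$, we write $\Tr_{H/H'}(v):=\sum_{h\in H/H'}hv$. This vector is fixed by $H$. Traces are transitive, and $g\Tr_{H/H'}(v)=\Tr_{gHg^{-1}/gH'g^{-1}}(gv)$. The following standard lemma will replace averaging.

\begin{lem}\label{pgroup}
Let $U$ be a finite dimensional $k$-representation of a finite $p$-group $Q$. Then
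\begin{equation*}
|Q|\dim\Tr_{Q/1}(U)\leq\dim U\leq|Q|\dim U^Q.
\end{equation*}
\end{lem}
\begin{proof}
A map of $k[Q]$-modules is injective if it is injective on $Q$-invariants. Choose $u_1,\dots,u_r\in U$ whose traces form a basis of $\Tr_{Q/1}(U)$. The invariants of $k[Q]$ are spanned by $\sum_{q\in Q}q$, so the map $k[Q]^r\to U$ given by the $u_i$ is injective. This is the first inequality. For the second, choose a linear projection $\mathrm{pr}\colon U\to U^Q$. The map $u\mapsto(q\mapsto\mathrm{pr}(qu))$ embeds $U$ in the space of functions $Q\to U^Q$.
\end{proof}

Now let $R$ be a complete noetherian local ring with maximal ideal $\mathfrak{m}$ and residue field $k$. A representation $\pi$ of $G$ on an $R$-module is \emph{smooth} if each vector is fixed by an open subgroup and killed by a power of $\mathfrak{m}$. Let $A_H$ be a direct summand of the $\Zp$-module $A$ and let $H$ be its preimage in $N_0$. The ring $\Lambda_H:=R\bs A/A_H\js$ acts on $\pi^H$, and so does the Hecke operator
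\begin{equation*}
F_H(v):=\Tr_{H/sHs^{-1}}(sv),\qquad\hbox{with}\qquad F_H^m(v)=\Tr_{H/s^mHs^{-m}}(s^mv).
\end{equation*}
It is semilinear for the endomorphism $\varphi$ of $\Lambda_H$ induced by multiplication by $p$. For a $\Lambda_H$-module $W$ put $\varphi^{m*}W:=\Lambda_H\otimes_{\varphi^m,\Lambda_H}W$. If $A/A_H\cong\Zp^g$, then $\varphi^{m*}$ is exact and multiplies lengths by $p^{gm}$. We write $1\otimes F_H^m\colon\varphi^{m*}\pi^H\to\pi^H$ for the linearization of $F_H^m$.

In the case $H=N'_0$ we write $\Lambda$ and $S$ instead of $\Lambda_H$ and $F_H$. For general $H$, taking the trace first up to $N'_0\cdot s^mHs^{-m}$ and then up to $H$ gives
\begin{equation}\label{FS}
F_H^m(v)=\Tr_{A_H/p^mA_H}(S^mv)\qquad(v\in\pi^H).
\end{equation}

Breuil's functor corresponds to the kernel $H=N_\ell$ of the homomorphism
\begin{equation*}
\ell\colon N_0\to o_L^\Delta\to\Zp,\qquad(x_\alpha)_\alpha\mapsto\sum_{\alpha\in\Delta}\mathrm{tr}_{L/\Qp}(x_\alpha).
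\end{equation*}
Here $N_0/N_\ell\cong\Zp$ and $\Lambda_H=R\bs X\js$, and we write $F$ for $F_H$. Let $\mathcal{M}(\pi)$ be the set of finitely generated $R\bs X\js[F]$-submodules $W\subseteq\pi^{N_\ell}$ which are stable under $\Gamma:=\xi(\Zp^\times)$ and whose Pontryagin dual $W^\vee$ is finitely generated over $R\bs X\js$. This set is closed under finite sums. Following \cite{Br} we put
\begin{equation*}
\DD(\pi):=\varprojlim_{W\in\mathcal{M}(\pi)}W^\vee[1/X].
\end{equation*}
The transition maps are surjective, and each $W^\vee[1/X]$ is an \'etale $(\varphi,\Gamma)$-module \cite{Br}. We need the \'etale property in the following form.

\begin{lem}\label{etale}
For $W\in\mathcal{M}(\pi)$ the kernel of $1\otimes F\colon\varphi^*W\to W$ is finite.
\end{lem}
\begin{proof}
The module $W$ is killed by some $\mathfrak{m}^h$. The cokernel of $1\otimes F$ is generated over $R\bs X\js$ by finitely many smooth vectors, so it is finite. Hence the dual map $W^\vee\to(\varphi^*W)^\vee\cong\varphi^*(W^\vee)$ becomes injective after inverting $X$. Both sides then have the same finite length over $(R/\mathfrak{m}^h)\bg X\jg$, so the map becomes bijective. Its cokernel is therefore finitely generated and killed by a power of $X$, hence finite.
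\end{proof}

\section{Vectors fixed by congruence subgroups}\label{fixed}

In this section and the next one $R=k$, and $\pi$ is a smooth representation of $G$ over $k$ with $\mu(\pi)<\infty$.

\subsection{Volumes}

Let $V$ be a finite dimensional $\Lambda$-submodule of $\pi^{N'_0}$. Put $V_m:=\Lambda S^m(V)$. This is the image of $\varphi^{m*}V$ under $1\otimes S^m$. Since $V_{m+1}$ is a quotient of $\varphi^*V_m$, the sequence $p^{-em}\dim V_m$ is non-increasing. We define the \emph{volume} and the \emph{defect} of $V$ by
\begin{equation*}
\vol(V):=\lim_{m\to\infty}p^{-em}\dim V_m,\qquad\delta(V):=\dim V-\vol(V).
\end{equation*}

\begin{lem}\label{defect}
\begin{enumerate}[$(i)$]
\item If $V'\subseteq V$ is a $\Lambda$-submodule then $\delta(V')\leq\delta(V)$.
\item We have $p^{-em}\delta(V_m)\to0$ as $m\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
The defect is the limit of $p^{-em}$ times the dimension of the kernel of $1\otimes S^m$ on $\varphi^{m*}V$. As $\varphi^{m*}V'\subseteq\varphi^{m*}V$, this gives $(i)$. From $(V_m)_i=V_{m+i}$ we get $\vol(V_m)=p^{em}\vol(V)$. So $p^{-em}\delta(V_m)=p^{-em}\dim V_m-\vol(V)$, which gives $(ii)$.
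\end{proof}

For $0\leq n\leq2m$ we have $s^mN'_0s^{-m}\subseteq N'_n$, because the roots of $N'$ have height at least $2$. So we may define the partial traces
\begin{equation*}
\tau_{m,n}(v):=\Tr_{N'_n/s^mN'_0s^{-m}}(s^mv)\qquad(v\in\pi^{N'_0}).
\end{equation*}
For integers $c,j\geq0$ and $m\geq c$ let
\begin{equation*}
E_m(V,c,j):=k[N_j]\,\tau_{m,m+c}(V)
\end{equation*}
be the span of the $N_j$-translates of $\tau_{m,m+c}(V)$. The volume determines the size of these spaces.

\begin{lem}\label{growth}
For fixed $V$, $c$ and $j$ we have
\begin{equation*}
\lim_{m\to\infty}\frac{\dim E_m(V,c,j)}{p^{d(m+c-j)}}=p^{-ec}\vol(V).
\end{equation*}
\end{lem}
\begin{proof}
Let $m$ be large and put $n:=m+c$ and $E:=E_m(V,c,j)$. Since $N'_n$ and $N'_0$ are normal in $N_0$, the space $E$ is fixed by $N'_n$, and $\Tr_{N'_0/N'_n}$ commutes with the action of $N_0$. Therefore
\begin{equation*}
\Tr_{N'_0/N'_n}(E)=k[N_j]\,S^m(V).
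\end{equation*}
The translates of this space by the $p^{ej}$ elements of $A/p^jA$ span $V_m$. So its dimension is at least $p^{-ej}\dim V_m\geq p^{e(m-j)}\vol(V)$. The map $\Tr_{N'_0/N'_n}$ factors through $\Tr_{N'_j/N'_n}$, so the same lower bound holds for $\Tr_{N'_j/N'_n}(E)$. Lemma \ref{pgroup} for the group $N'_j/N'_n$ now gives
\begin{equation*}
\dim E\geq p^{(d-e)(n-j)}p^{e(m-j)}\vol(V)=p^{d(n-j)}p^{-ec}\vol(V).
\end{equation*}

For the upper bound fix $i\geq0$ and take $m$ so large that $m':=m-i$ satisfies $m'\geq j$ and $2m'\geq n$. By transitivity of traces we have $\tau_{m,n}=\tau_{m',n}\circ S^i$, so $E\subseteq k[N_j]\,\tau_{m',n}(V_i)$. For $x\in N_0$ we have
\begin{equation*}
s^{m'}xs^{-m'}\tau_{m',n}(v)=\tau_{m',n}(xv).
\end{equation*}
Hence $\tau_{m',n}(V_i)$ is stable under the subgroup $N'_n\cdot s^{m'}N_0s^{-m'}$ of $N_j$. This subgroup meets $N'$ in $N'_n$ and has image $p^{m'}A$ in $A$. So its index in $N_j$ is $p^{(d-e)(n-j)}p^{e(m'-j)}$, and
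\begin{equation*}
\dim E\leq p^{(d-e)(n-j)}p^{e(m'-j)}\dim V_i=p^{d(n-j)}p^{-ec}\cdot p^{-ei}\dim V_i.
\end{equation*}
We conclude by letting first $m$ and then $i$ tend to infinity.
\end{proof}

\begin{cor}\label{independent}
For fixed $V$, $c$ and $j$, the kernel of the summation map
\begin{equation*}
\bigoplus_{y\in N_0/N_j}yE_m(V,c,j)\to\pi
\end{equation*}
has dimension $o(p^{dm})$ as $m\to\infty$.
\end{cor}
\begin{proof}
The image is $E_m(V,c,0)$. By Lemma \ref{growth} both the source and the image have dimension $p^{d(m+c)}(p^{-ec}\vol(V)+o(1))$.
\end{proof}

\subsection{Translation along the flag variety}

So far only the action of $B$ has been used. We now show that the partial traces are traces over congruence subgroups. Call a pair $(t,n)$ with $t\in T^+$ and $n\geq1$ \emph{adapted} if
\begin{equation*}
\val(\alpha(t))\leq n\ \hbox{ for }\alpha\in\Delta\qquad\hbox{and}\qquad\val(\alpha(t))\geq n\ \hbox{ for }\alpha\in\Phi^+\setminus\Delta.
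\end{equation*}

\begin{lem}\label{cosets}
Let $(t,n)$ be adapted and put $J:=K_n\cap tKt^{-1}$. Then $J=(N_n\cap tN_0t^{-1})\oB_n$, and the inclusion $N'_n\subset K_n$ induces a bijection
\begin{equation*}
N'_n/tN'_0t^{-1}\to K_n/J.
\end{equation*}
\end{lem}
\begin{proof}
By \eqref{iwahori} we have $\oB_n\subseteq J$ and $K_n=N_n\oB_n$, whence the description of $J$. The condition on $\Phi^+\setminus\Delta$ says that $tN'_0t^{-1}\subseteq N'_n$. So $N'_n\cap J=tN'_0t^{-1}$, and the map is well defined and injective. The condition on $\Delta$ says that $u_\alpha(p^no_L)\subseteq J$ for $\alpha\in\Delta$. Hence
\begin{equation*}
K_n=N'_n\cdot\prod_{\alpha\in\Delta}u_\alpha(p^no_L)\cdot\oB_n=N'_nJ.\qedhere
\end{equation*}
\end{proof}

For the rest of this section let $c\geq1$, and let $V\subseteq\pi^{N'_0}$ be a finite dimensional $\Lambda$-submodule on which $p^cA$ acts trivially. We always write $n=m+c$.

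\begin{lem}\label{Knfixed}
For all sufficiently large $m$ and all $v\in V$, the vector $s^mv$ is fixed by $K_n\cap s^mKs^{-m}$, and
\begin{equation*}
\tau_{m,n}(v)=\Tr_{K_n/K_n\cap s^mKs^{-m}}(s^mv).
\end{equation*}
In particular $hE_m(V,c,j)\subseteq\pi^{K_n}$ for all $h\in K$ and $j\geq0$.
\end{lem}
\begin{proof}
Take $m\geq c$ so large that $\oB_n$ acts trivially on $V$. The pair $(s^m,n)$ is adapted. By Lemma \ref{cosets} and \eqref{iwahori} the group $s^{-m}K_ns^m\cap K$ is contained in $N_cN'_0\oB_n$, so it fixes $v$. The formula follows from the bijection in Lemma \ref{cosets}. The last assertion holds because $K_n$ is normal in $K$.
\end{proof}

The space $E_m(V,c,j)$ should be pictured as supported on the open subset $N_j\oB/\oB$ of the flag variety. In order to add up the contributions of different open subsets, we rewrite its translates under $G$ as translates under $N$.

\begin{lem}\label{transport}
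Let $C$ be a compact subset of $T^+\oN$. There are an integer $b\geq0$ and a finite dimensional $\Lambda$-submodule $V^\sharp\subseteq\pi^{N'_0}$ such that
\begin{equation*}
g\,\tau_{m,n}(V)\subseteq k[N_{n-b}]\,\tau_{m,n+b}(V^\sharp)
\end{equation*}
for all sufficiently large $m$ and all $g\in C$.
\end{lem}
\begin{proof}
Write $g=t\bar u$, where $t$ lies in a compact set $C_T\subset T^+$ and $\bar u$ in a compact subset of $\oN$. By smoothness the span of $N_0C_TV$ is finite dimensional. Let $V^\sharp$ be its subspace of $N'_0$-invariants. Choose $b$ such that $\val(\alpha(t))\leq b$ for all $t\in C_T$ and $\alpha\in\Delta$, and such that
\begin{equation*}
K_{n+b}\subseteq gK_ng^{-1}\subseteq K_{n-b}\qquad(g\in C,\ n>b).
\end{equation*}
To see that the latter is possible, embed $\mathbf{G}$ in a general linear group over $o_L$ and bound the matrix entries of $g^{\pm1}$.

As $m\to\infty$, the elements $\bar u_m:=s^{-m}\bar us^m$ tend to $1$ uniformly in $g\in C$. Take $m$ so large that Lemma \ref{Knfixed} applies, that $b<n$ and $n+b\leq2m$, that all the $\bar u_m$ lie in $K$, and that $\oB_{n-b}$ and all the $\bar u_m$ act trivially on $V$. Put $t':=s^mt$. Then $(t',n+b)$ is adapted and $gs^m=t'\bar u_m$.

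Let $v\in V$ and put $P:=gK_ng^{-1}$ and $J:=P\cap t'Kt'^{-1}$. Conjugating the statement of Lemma \ref{Knfixed} by $g$, we find that $J$ fixes $t'v$ and that
\begin{equation*}
g\,\tau_{m,n}(v)=\Tr_{P/J}(t'v).
\end{equation*}
The subgroup $K_{n+b}$ is normal in $P$. So the right hand side equals $\Tr_{P/K_{n+b}J}(w)$, where
\begin{equation}\label{w}
w:=\Tr_{K_{n+b}J/J}(t'v)=\Tr_{K_{n+b}/K_{n+b}\cap t'Kt'^{-1}}(t'v).
\end{equation}
By Lemma \ref{cosets} and transitivity of traces we have
\begin{equation*}
w=\Tr_{N'_{n+b}/t'N'_0t'^{-1}}(t'v)=\tau_{m,n+b}\bigl(\Tr_{N'_0/tN'_0t^{-1}}(tv)\bigr)\in\tau_{m,n+b}(V^\sharp).
\end{equation*}
By \eqref{iwahori} the group $\oB_{n-b}$ lies in $t'Kt'^{-1}$ and fixes $t'v$. It also normalizes $K_{n+b}$. So it fixes $w$, by the last expression in \eqref{w}. Since $P\subseteq K_{n-b}=N_{n-b}\oB_{n-b}$, every $P$-translate of $w$ is an $N_{n-b}$-translate of $w$. Hence $g\,\tau_{m,n}(v)\in k[N_{n-b}]w$.
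\end{proof}

\begin{pro}\label{isotropic}
If $c\geq1$ and $p^cA$ acts trivially on the finite dimensional $\Lambda$-submodule $V\subseteq\pi^{N'_0}$, then $\vol(V)\leq\mu(\pi)\,p^{ec}$.
\end{pro}
\begin{proof}
Let $\varepsilon>0$. The big cell $N\oB/\oB$ is open. Its complement consists of the $L$-points of a proper closed subvariety, so it has measure zero for the $K$-invariant probability measure on $G/\oB$. Hence there is a $j\geq1$ such that the big cell contains $r\geq(1-\varepsilon)f_j$ distinct $K_j$-orbits
\begin{equation*}
h_1N_j\oB/\oB,\ \dots,\ h_rN_j\oB/\oB\qquad(h_i\in K).
\end{equation*}
The sets $h_iN_j$ are compact subsets of $N\oB\cong N\times T\times\oN$. So there are an integer $a\geq0$ and a compact set $C\subset T^+\oN$ with $s^ah_iN_j\subseteq N_0C$ for all $i$. Let $b$ and $V^\sharp$ be given by Lemma \ref{transport}. The sets
\begin{equation*}
\Omega_i:=N_0\cap s^ah_iN_j\oB
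\end{equation*}
are pairwise disjoint, compact and open in $N_0$. Choose $j'$ such that each of them is a union of cosets $yN_{j'}$. None of these choices depends on $m$.

Every element of $s^ah_iN_j$ has the form $yg$ with $y\in\Omega_i$ and $g\in C$. For large $m$ we have $n-b\geq j'$, so Lemma \ref{transport} gives
\begin{equation*}
s^ah_iE_m(V,c,j)\subseteq\sum_{y\in\Omega_i/N_{j'}}yE_m(V^\sharp,c+b,j').
\end{equation*}
The index sets on the right are disjoint for different $i$. By Corollary \ref{independent} for $V^\sharp$, the kernel of the summation map $\bigoplus_is^ah_iE_m(V,c,j)\to\pi$ therefore has dimension $o(p^{dm})$. We translate by $s^{-a}$ and use Lemmata \ref{Knfixed} and \ref{growth} to obtain
\begin{align*}
\dim\pi^{K_n}&\geq\dim\sum_{i=1}^rh_iE_m(V,c,j)\geq r\dim E_m(V,c,j)-o(p^{dm})\\
&\geq(1-\varepsilon)f_jp^{d(n-j)}p^{-ec}\vol(V)-o(p^{dm}).
\end{align*}
Here $f_jp^{d(n-j)}=f_n$, and $n=m+c$ runs through all large integers. Hence $\mu(\pi)\geq(1-\varepsilon)p^{-ec}\vol(V)$ for every $\varepsilon>0$.
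\end{proof}

\section{The dimension of the $(\varphi,\Gamma)$-module}\label{rank}

Let $W\in\mathcal{M}(\pi)$. The subspace of $W$ killed by $X^{p^c}$ has dimension of order $p^c$, whereas the bound in Proposition \ref{isotropic} has order $p^{ec}$. For $e>1$ we therefore need the following stronger form of that proposition.

\begin{pro}\label{anisotropic}
Let $V\subseteq\pi^{N'_0}$ be a finite dimensional $\Lambda$-submodule, and let $A'\subseteq A$ be any open subgroup acting trivially on $V$. Then
\begin{equation*}
\vol(V)\leq\mu(\pi)\,[A:A'].
\end{equation*}
\end{pro}
\begin{proof}
Let $m\geq1$. The group $p^mA'$ acts trivially on $V_m$. Let $V'$ be the $\Lambda$-submodule of $p^mA$-invariants in $V_m$. Lemma \ref{pgroup} for the group $p^mA/p^mA'$ gives
\begin{equation*}
p^{em}\vol(V)\leq\dim V_m\leq[A:A']\dim V'.
\end{equation*}
By Proposition \ref{isotropic} with $c=m$ and Lemma \ref{defect} $(i)$ we have
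\begin{equation*}
\dim V'=\vol(V')+\delta(V')\leq\mu(\pi)p^{em}+\delta(V_m).
\end{equation*}
We divide by $p^{em}$, let $m\to\infty$, and apply Lemma \ref{defect} $(ii)$.
\end{proof}

\begin{pro}\label{corank}
Let $H\subseteq N_0$ be the preimage of a direct summand $A_H\subseteq A$ with $A/A_H\cong\Zp^g$ and $g\geq1$. Let $W\subseteq\pi^H$ be an $F_H$-stable $\Lambda_H$-submodule such that $W^\vee$ is finitely generated over $\Lambda_H$, of rank $r$. Let $Z$ be the kernel of $1\otimes F_H\colon\varphi^*W\to W$, and assume that $Z^\vee$ is a torsion $\Lambda_H$-module. Then $r\leq\mu(\pi)$.
\end{pro}
\begin{proof}
Fix $j\geq0$ and put $V:=W^{p^jA}$. Its dual is the quotient of $W^\vee$ by the maximal ideal of the subring $\varphi^j(\Lambda_H)$. Over this subring $W^\vee$ is finitely generated of rank $rp^{gj}$. So $V$ is finite dimensional, and $\dim V\geq rp^{gj}$ by Nakayama's lemma.

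The module $Z^\vee$ is finitely generated of Krull dimension at most $g-1$. The augmentation ideal of $p^iA$ generates an ideal of $\Lambda_H$ that contains the $gp^i$-th power of the maximal ideal. Hence there is a constant $\kappa$ with
\begin{equation*}
\dim Z^{p^iA}\leq\kappa\,p^{(g-1)i}\qquad\hbox{for all }i\geq0.
\end{equation*}

The map $1\otimes F_H^m\colon\varphi^{m*}W\to W$ is the composite of the maps $\varphi^{i*}(1\otimes F_H)$ for $i=m-1,\dots,0$, whose kernels are the modules $\varphi^{i*}Z$. The group $p^{j+m}A$ acts trivially on $\varphi^{m*}V$ and on its successive images. Moreover, $(\varphi^{i*}Z)^{p^{j+m}A}=\varphi^{i*}(Z^{p^{j+m-i}A})$. So the kernel of $1\otimes F_H^m$ on $\varphi^{m*}V$ has dimension at most
\begin{equation*}
\sum_{i=0}^{m-1}\kappa\,p^{gi+(g-1)(j+m-i)}\leq\kappa\,p^{(g-1)j+gm},
\end{equation*}
and therefore
\begin{equation*}
\dim\Lambda_HF_H^m(V)\geq p^{gm}\bigl(rp^{gj}-\kappa\,p^{(g-1)j}\bigr).
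\end{equation*}

Now we view $V$ as a $\Lambda$-submodule of $\pi^{N'_0}$. The group $p^mA_H$ acts trivially on $V_m$, and by \eqref{FS} we have $\Tr_{A_H/p^mA_H}(V_m)=\Lambda_HF_H^m(V)$. Lemma \ref{pgroup} gives $\dim V_m\geq p^{(e-g)m}\dim\Lambda_HF_H^m(V)$, whence
\begin{equation*}
\vol(V)\geq rp^{gj}-\kappa\,p^{(g-1)j}.
\end{equation*}
On the other hand the subgroup $A_H+p^jA$, which has index $p^{gj}$ in $A$, acts trivially on $V$. So $\vol(V)\leq\mu(\pi)p^{gj}$ by Proposition \ref{anisotropic}. We obtain $r-\kappa p^{-j}\leq\mu(\pi)$ for every $j$, and $\kappa$ does not depend on $j$.
\end{proof}

We are now ready to prove the main result.

\begin{thm}\label{main}
Let $G$ be the group of $L$-points of a split connected reductive group with connected centre, as above, and let $\pi$ be a smooth representation of $G$ over $k$. Then
\begin{equation*}
\dim_{k\bg X\jg}\DD(\pi)\leq\liminf_{n\to\infty}\frac{\dim_k\pi^{K_n}}{f_n}.
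\end{equation*}
In particular, if $\pi$ is admissible and $\GK(\pi)\leq d$, then $\DD(\pi)$ is a finite dimensional \'etale $(\varphi,\Gamma)$-module. If $\GK(\pi)<d$, then $\DD(\pi)=0$.
\end{thm}
\begin{proof}
We may assume that the right hand side $\mu(\pi)$ is finite. Let $W\in\mathcal{M}(\pi)$. By Lemma \ref{etale}, Proposition \ref{corank} applies with $H=N_\ell$ and $g=1$. It gives $\dim_{k\bg X\jg}W^\vee[1/X]\leq\mu(\pi)$. Choose $W$ for which this dimension is maximal. The projective system is directed with surjective transition maps, so $\DD(\pi)=W^\vee[1/X]$.
\end{proof}

\begin{rems}
\begin{enumerate}
\item The inequality is sharp for every $G$. Let $\sigma$ be a finite dimensional smooth representation of $T$ and let $\pi=\Ind_{\oB}^G\sigma$. For large $n$ we have $\dim\pi^{K_n}=f_n\dim\sigma$. The $N_\ell$-invariant functions supported on $\oB N_0$ form a module $W\cong C^\infty(\Zp,\sigma)$. For $\phi\in W$ the function $F\phi$ is supported on $p\Zp$ and satisfies $(F\phi)(px)=\sigma(s)\phi(x)$. So $W$ is generated by the constant functions, it lies in $\mathcal{M}(\pi)$, and $W^\vee$ has rank $\dim\sigma=\mu(\pi)$. For $p>2$ equality also holds for the supersingular representations of $\GL_2(\Qp)$, where both sides are $2$ by \cite{Co} and \cite{Mor}.

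\item The bound $d$ on the Gelfand--Kirillov dimension is optimal. Let $T$ act on $\sigma=C^\infty(\Zp,k)$ by translation, through a continuous homomorphism $T\to\Zp$ which is nontrivial on $T\cap K$. Then $\pi=\Ind_{\oB}^G\sigma$ is admissible with $\GK(\pi)=d+1$. As $\sigma$ is a union of finite dimensional subrepresentations, the previous remark shows that $\DD(\pi)$ is infinite dimensional.

\item Let $L=\Qp$. By \cite{EZ}, $\DD(\pi)$ is the pseudocompact completion of the base change along $\ell$ of the \'etale hull of the Schneider--Vign\'eras module of $\pi$. So Theorem \ref{main} is also a finiteness theorem for that completion. The case $H=N'_0$ of Proposition \ref{corank} shows that all the \'etale modules in the projective system defining the multivariable functor $D^\vee_\Delta(\pi)$ of \cite{Z3} have rank at most $\mu(\pi)$.
\end{enumerate}
\end{rems}

\section{Further results on families and Banach representations}\label{further}

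Let $R$ again be a complete noetherian local ring with maximal ideal $\mathfrak{m}$ and residue field $k$. The ring $\mathcal{O}_{\mathcal{E},R}:=\varprojlim_h(R/\mathfrak{m}^h)\bg X\jg$ is complete, noetherian and local. Its maximal ideal is generated by $\mathfrak{m}$, and its residue field is $k\bg X\jg$. The main examples of smooth representations over $R$ are the Pontryagin duals of completed homology and of the patched modules of \cite{CEG}, where $R$ is a Hecke algebra or a deformation ring.

\begin{thm}\label{families}
Let $\pi$ be a smooth representation of $G$ over $R$ such that $\mu(\pi[\mathfrak{m}])<\infty$. Then $\DD(\pi)$ is generated over $\mathcal{O}_{\mathcal{E},R}$ by at most $\mu(\pi[\mathfrak{m}])$ elements.
\end{thm}
\begin{proof}
For $W\in\mathcal{M}(\pi)$ put $D_W:=W^\vee[1/X]$. This is an $\mathcal{O}_{\mathcal{E},R}$-module of finite length. The submodule $W[\mathfrak{m}]\subseteq\pi[\mathfrak{m}]^{N_\ell}$ is stable under $F$, and its dual is $W^\vee/\mathfrak{m}W^\vee$. As $\varphi^*$ is exact, Lemma \ref{etale} shows that $1\otimes F$ has finite kernel on $\varphi^*(W[\mathfrak{m}])$. So Proposition \ref{corank} for the representation $\pi[\mathfrak{m}]$ gives
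\begin{equation*}
\dim_{k\bg X\jg}D_W/\mathfrak{m}D_W\leq\mu(\pi[\mathfrak{m}]).
\end{equation*}
Choose $W_0$ for which this dimension takes its maximal value $r$. Directed projective limits of modules of finite length are exact, so a basis of $D_{W_0}/\mathfrak{m}D_{W_0}$ lifts to $\DD(\pi)$. We obtain a continuous map $\mathcal{O}_{\mathcal{E},R}^r\to\DD(\pi)$. By Nakayama's lemma its composite with the projection to $D_W$ is surjective for every $W\supseteq W_0$. So it is a map of pseudocompact modules with dense image, and hence surjective.
\end{proof}

Let $E$ be a finite extension of $\Qp$ with ring of integers $o_E$, uniformizer $\varpi$ and residue field $k$. Let $\Pi$ be an admissible unitary $E$-Banach representation of $G$ with an invariant open bounded lattice $\Theta$. Then $\Pi/\Theta$ is a smooth representation over $o_E$, and its $\varpi$-torsion is isomorphic to $\Theta/\varpi\Theta$. We put
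\begin{equation*}
\DD(\Pi):=\DD(\Pi/\Theta)[1/p].
\end{equation*}
This is a vector space over Fontaine's field $\mathcal{E}:=\mathcal{O}_{\mathcal{E},o_E}[1/p]$. It does not depend on $\Theta$, as any two such lattices are commensurable. The Gelfand--Kirillov dimension of $\Pi$, that is, the dimension of its dual as an Iwasawa module, equals that of $\Theta/\varpi\Theta$ (cf.\ \cite{DPS1}).

\begin{cor}\label{banach}
If $\GK(\Pi)\leq d$, then $\DD(\Pi)$ is an \'etale $(\varphi,\Gamma)$-module over $\mathcal{E}$ of finite dimension at most $\mu(\Theta/\varpi\Theta)$. It therefore corresponds to a continuous $E$-linear representation of $\mathrm{Gal}(\overline{\mathbb{Q}}_p/\Qp)$ of the same dimension. If $\GK(\Pi)<d$, then $\DD(\Pi)=0$.
\end{cor}
\begin{proof}
Apply Theorem \ref{families} to $D:=\DD(\Pi/\Theta)$. For each $h$ the module $D/\varpi^hD=\varprojlim_WD_W/\varpi^hD_W$ then has finite length. So it equals one of the terms of the limit and is \'etale. Hence $D$ is \'etale, and Fontaine's equivalence \cite{Fo} applies.
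\end{proof}

\begin{cor}
Let $p>2$ and let $L$ be any finite extension of $\Qp$. Let $\Pi$ be an admissible unitary Banach representation of $\GL_2(L)$ whose locally $\Qp$-analytic vectors have an infinitesimal character. Then $\DD(\Pi)$ is finite dimensional over $\mathcal{E}$.
\end{cor}
\begin{proof}
The main theorem of \cite{So} states that under these hypotheses $\GK(\Pi)\leq[L:\Qp]$. For $\GL_2(L)$ we have $d=[L:\Qp]$, so Corollary \ref{banach} applies.
\end{proof}

Hecke eigenspaces in completed cohomology have infinitesimal characters in great generality \cite{DPS2}. The corollary thus applies to such eigenspaces with no condition on the ramification of $L$ and no genericity condition on the local Galois representation. We end with three problems that our method does not settle.

\begin{que}
Is $\DD$ exact on admissible representations of Gelfand--Kirillov dimension at most $d$? It is exact on the subcategories studied in \cite{Br} and \cite{BHHMS}.
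\end{que}

\begin{que}
Is there an irreducible admissible $\pi$ with $\DD(\pi)$ of infinite dimension? By Theorem \ref{main} it would satisfy $\GK(\pi)>d$.
\end{que}

\begin{que}
Let $\pi$ be a supersingular representation of $\GL_n(L)$ with $n\geq2$ and $0<\mu(\pi)<\infty$. Can equality hold in Theorem \ref{main} for a group other than $\GL_2(\Qp)$?
\end{que}

\end{document}
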